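# The Kuramoto model with unimodal frequencies: uniqueness of synchrony and global stability of incoherence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Dai Pra and den Hollander that the self-consistency map of the noisy Kuramoto model is strictly concave for every symmetric unimodal frequency distribution. Hence the synchronized state is unique and exists exactly above the linear stability threshold $K_c$. We also prove that below $K_c$, with or without noise, the order parameter of every solution tends to zero. For $N$ noiseless oscillators with random frequencies and $K<K_c$, the long-time mean square of the order parameter is $O(1/N)$, uniformly in the initial phases. This settles the subcritical case of a problem of Kopell.

## 1. Problems and results

Let $\mu$ be a probability measure on $\mathbb R$, let $K>0$, and let $D\ge0$. The Kuramoto equation for the phase distributions $q_t(\cdot|\omega)$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$ is

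$$
\partial_tq=D\partial_\theta^2q-\partial_\theta\big[(\omega+K\operatorname{Im}(re^{-i\theta}))q\big],
\qquad r(t)=\iint e^{i\theta}q_t(d\theta|\omega)\,\mu(d\omega). \tag{1}
$$

Initial data may be arbitrary probability measures. For $D=0$, solutions are transported along characteristics. Empirical measures give the classical system

$$
\dot\theta_j=\omega_j+\frac KN\sum_{k=1}^N\sin(\theta_k-\theta_j),
\qquad r_N=\frac1N\sum_{j=1}^N e^{i\theta_j}. \tag{2}
$$

We call $\mu$ *symmetric unimodal* if it is a mixture of uniform laws on intervals $[-a,a]$, $a\ge0$. This includes every even density that is nonincreasing on $(0,\infty)$. Put

$$
p_\sigma(y)=\frac{\sigma}{\pi(\sigma^2+y^2)},\qquad g_D=p_D*\mu,\qquad K_*=\frac2{\pi\|g_D\|_\infty},
$$

where $g_0=g$ is the density of $\mu$. For symmetric unimodal $\mu$, the constant $K_*$ equals $K_c=2/(\pi g_D(0))$. This is the linear stability threshold of the *incoherent state* $q=1/2\pi$ [SM].

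### Uniqueness of the synchronized state

For $D>0$, let $q_{x,\omega}$ be the probability density solving $Dq''=((\omega-x\sin\theta)q)'$, and set

$$\Psi(x)=\iint\cos\theta\;q_{x,\omega}(\theta)\,d\theta\,\mu(d\omega).$$

For symmetric $\mu$, stationary states correspond, up to rotation, to the solutions $r\ge0$ of $r=\Psi(Kr)$ [Sa].

The conjecture that $\Psi$ is strictly concave for unimodal $\mu$ goes back to [DH, dH], and is recorded as open in [GLP, §2.3]. It was known for $\mu=\delta_0$ [Pe]. Giacomin, Luçon and Poquet [GLP] proved concavity on a bounded range, and uniqueness, when the disorder is sufficiently weak depending on $K$. Munoz [Mu] recently proved an analogue for a mean field game without frequency disorder.

**Theorem A.** *Let $D>0$ and let $\mu$ be symmetric unimodal. Then $\Psi''(x)<0$ for all $x>0$.*

*For $K\le K_c$, incoherence is the only stationary state. For $K>K_c$ there is exactly one other, up to rotation. Its order parameter is continuous and strictly increasing in $K$, and tends to $0$ as $K\downarrow K_c$. There are no nonuniform rotating waves of nonzero speed.*

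### Global stability of incoherence

Strogatz [St] lists global stability as an open problem. Local nonlinear stability for $D=0$ was proved in [Ch, FGG, Di]. The best global result I know is Dietert's [Di]: for $D=0$ and data of finite energy, $r\in L^2(0,\infty)$ if

$$K<2\Big/\int_0^\infty|\hat g|.$$

For symmetric unimodal $g$, this constant equals $K_c$ only when $\hat g\ge0$, as for Gaussian and Cauchy laws. (The identification of the two constants in [DF] needs this hypothesis.) For a uniform law the condition is empty.

At the threshold itself we use the following nondegeneracy condition:

$$g_D(y)\le\|g_D\|_\infty\Big(1-\frac{\delta y^2}{1+y^2}\Big)\quad\text{for some }\delta\in(0,1]\text{ and all }y. \tag{3}$$

For symmetric unimodal $\mu$, it holds whenever $D>0$, and also when $D=0$ and $g''(0)<0$.

**Theorem B.** *Let $D\ge0$ and let $\mu$ be any law with $g_D$ bounded. Suppose that $K<K_*$, or that $K=K_*$ and (3) holds. Then $r(t)\to0$ for every solution of (1). Moreover:*

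1. *If $D>0$, then $q_t\to1/2\pi$ uniformly in $(\theta,\omega)$. The convergence is exponential if $K<K_*$.*
2. *If $D=0$ and the initial law on $\mathbb T\times\mathbb R$ has a density, the solution converges weakly to incoherence.*
3. *If $D=0$ and $K<K_*$, every solution satisfies*
$$\int_0^\infty|r|^2dt\le\frac{\log4}{K(1-K/K_*)}.$$

For symmetric unimodal laws the range of $K$ is optimal, since synchronized stationary states exist above $K_c$.

### Finitely many oscillators

Strogatz [St] records a problem posed by Kopell in 1986. It asks for a proof that, for large $N$ and most frequencies and initial phases, $|r_N|$ stays within $O(N^{-1/2})$ of Kuramoto's value $r_\infty(K)$ for a large fraction of the time. Here $r_\infty(K)$ is the largest solution $r\ge0$ of

$$r=Kr\int_{-1}^1\sqrt{1-s^2}\,g(Krs)\,ds.$$

It vanishes for $K<K_c$.

The standard mean-field estimate loses a factor $e^{Ct}$, so it gives no information as $t\to\infty$ at fixed $N$. The rigorous long-time results I know concern strong coupling [MP], or KAM theory for coupling small depending on $N$ (see [DF]). Non-rigorous fluctuation theories include [BC, OG].

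**Theorem C.** *Let $\omega_1,\dots,\omega_N$ be independent with bounded density $g$, and let $K<2/(\pi\|g\|_\infty)$. There are a constant $C=C(K,\|g\|_\infty)$ and a function $X_N\ge0$ of the frequencies, with $\mathbb EX_N\le C$, such that for all initial phases and all $T>0$,*

$$\frac1T\int_0^T|r_N|^2dt\le\frac CT+\frac{X_N}N.$$

*The order $1/N$ is optimal: for almost all initial phases, the liminf of the left side as $T\to\infty$ is at least $1/N$.*

By Markov's inequality, the following therefore holds with probability at least $1-\delta$. For all initial phases and all $T\ge N$, we have $|r_N|\le\sqrt{2C}/(\delta\sqrt N)$ outside a fraction $\delta$ of $[0,T]$. This is Kopell's statement for $K<K_c$.

For arbitrary coupling we obtain a one-sided result.

**Theorem D.** *Let $K>0$ and $T_N\to\infty$. Suppose that the empirical frequency laws $\mu_N$ converge weakly to a symmetric unimodal density $g$. Then*

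$$\limsup_{N\to\infty}\ \sup_{\theta(0)}\ \frac1{T_N}\int_0^{T_N}|r_N|^2dt\le r_\infty(K)^2 .$$

We do not prove a matching lower bound above $K_c$, nor stability of the synchronized state.

### Method

Mun and Rosenzweig [MR] study identical oscillators with a two-mode interaction. They reduce the problem to Bessel-function equations for the order parameters. Following [LV], they then turn sign information *at critical points only* into a global statement, which identifies when the transition occurs at the linear threshold.

Our proof of Theorem A, for distributed frequencies, has a similar structure. There is no free energy here, so we use a harmonic function of the complexified frequency instead. Lemma 1 reduces concavity to a Bessel inequality at critical points. For Theorems B–D, the order parameter becomes a time-dependent field, and the work done by this field is again harmonic in the frequency.

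## 2. A maximum principle

**Lemma 1.** *Let $f$ be continuous on the closed first quadrant, holomorphic inside, real on the real axis, and $O(|\nu|^{-2})$ at infinity. Put*

$$H(a)=\int_0^a\operatorname{Re}f(i\omega)\,d\omega .$$

*Then $H(a)\to0$ as $a\to\infty$. If $H(a)\ge0$ for some $a>0$, then $H$ attains its maximum at some $a_0>0$ with*

$$\operatorname{Re}f(ia_0)=0,\qquad\operatorname{Im}f(ia_0)\le0.$$

*Proof.* The function $\Phi(\nu)=\operatorname{Im}\int_0^\nu f$ is harmonic, is $C^1$ up to the boundary, and vanishes on the real axis. Integration along circular arcs gives $\Phi=O(1/|\nu|)$. Also $\Phi(ia)=H(a)$.

By the maximum principle and the hypothesis, $\Phi$ attains its maximum over the quadrant at some $ia_0$ with $a_0>0$. There its tangential derivative $\operatorname{Re}f(ia_0)$ vanishes, and its inward derivative $\operatorname{Im}f(ia_0)$ is nonpositive. ∎

## 3. Proof of Theorem A

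By scaling, take $D=1$. In this section primes denote derivatives in $x$.

### Bessel representation

Let $x>0$, and let $(y_n)_{n\ge0}$ be a rapidly decreasing sequence satisfying

$$y_{n-1}-y_{n+1}=\frac{2(n+\nu)}x\,y_n\qquad(n\ge1).$$

Multiplying by $\bar y_n$ and summing real parts gives

$$\operatorname{Re}(y_0\bar y_1)=\frac2x\sum_{n\ge1}(n+\operatorname{Re}\nu)|y_n|^2. \tag{4}$$

The modified Bessel functions $y_n=I_{\nu+n}(x)$ satisfy this recurrence. Hence $I_\nu(x)\ne0$ for $\operatorname{Re}\nu>-1$, and

$$R(\nu,x)=I_{\nu+1}(x)/I_\nu(x)$$

is holomorphic in $\nu$ there.

The coefficients $\int e^{in\theta}q_{x,\omega}\,d\theta$ satisfy the recurrence with $\nu=-i\omega$. By (4), a rapidly decreasing solution is determined by $y_0$. This gives the classical formula

$$\int e^{i\theta}q_{x,\omega}\,d\theta=R(-i\omega,x).$$

The power series of $I_\nu$ shows that

$$R(\nu,x)=\frac{x}{2(\nu+1)}+O(|\nu|^{-2})\qquad(\operatorname{Re}\nu\ge0,\ \nu\to\infty), \tag{5}$$

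locally uniformly in complex $x$. By Cauchy's estimates we may differentiate (5) in $x$. In particular $R''=O(|\nu|^{-2})$.

Write $R(i\omega,x)=u+iv$. Then $u$ is even in $\omega$, $v$ is odd, and $\Psi=\int u\,d\mu$. Define

$$
P(x)=|\Gamma(1+i\omega)I_{i\omega}(x)|^2=\sum_{k\ge0}c_kx^{2k},
\qquad c_k=\frac{(1/2)_k}{k!\prod_{j=1}^k(j^2+\omega^2)}.
$$

The series is the standard product formula [DLMF, §10.31]. Use $R=I_\nu'/I_\nu-\nu/x$ and the Wronskian $I_\nu I_{-\nu}'-I_\nu'I_{-\nu}=-2\sin(\pi\nu)/(\pi x)$ to obtain

$$u=\frac{P'}{2P},\qquad v=-\frac{\omega(P-1)}{xP}. \tag{6}$$

Thus $u>0$, and $v<0$ when $\omega>0$.

The product integral [DLMF, §10.32] gives

$$|I_{i\omega}(x)|^2=\frac2{\pi^2}\int_0^{\pi/2}\!\!\int_0^\pi e^{2x\cos t\cos\phi}\cosh(2\omega t)\,d\phi\,dt.$$

So $P$ is the Laplace transform of a positive measure that is not a point mass. Therefore $(\log P)''>0$, that is, $u'>0$.

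Finally, $xR'=x-(2\nu+1)R-xR^2$. Differentiating twice gives

$$xR'''=-(3+2\nu+2xR)R''-2R'(2R+xR').$$

Put $U=xu$ and $V=\omega/P$, so that $i\omega+xR=U+iV$. Taking real parts, we find that **at every zero of $u''$**,

$$xu'''=2Vv''-2u'(2u+xu')+2v'(2v+xv'). \tag{7}$$

### The sign at critical points

**Lemma 2.** *Let $\omega,x>0$. If $u''(x)=0$, then $v''(x)>0$.*

*Proof.* Fix $\omega$ and let $\varphi=xu'-u$. Then $\varphi(0)=0$ and $\varphi'=xu''$.

*Step 1: at a zero of $u''$ we have $\varphi v''>0$.*

Use the variable $s=x^2$, and put

$$\alpha=\frac ux=\frac{P_s}{P},\qquad\beta=\frac vx=-\frac{\omega(P-1)}{sP}.$$

Writing $\operatorname{Wr}$ for the Wronskian in $s$, we have

$$\alpha_s\beta_{ss}-\alpha_{ss}\beta_s=\operatorname{Wr}(1,\alpha,\beta)=\frac{\omega}{(sP)^3}\operatorname{Wr}(P-1,\,sP_s,\,sP).$$

The last three functions have no constant term. For $k\ge1$, their coefficients of $s^k$ are $c_k$, $kc_k$ and $b_kc_k$, where

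$$b_k=\frac{c_{k-1}}{c_k}=\frac{k(k^2+\omega^2)}{k-\frac12}=k^2+\frac k2+\frac14+\omega^2+\frac{\frac18+\frac{\omega^2}2}{k-\frac12}.$$

This sequence is strictly convex. By the Cauchy–Binet formula,

$$
\operatorname{Wr}(P-1,sP_s,sP)=\sum_{1\le j<k<l}c_jc_kc_l
\begin{vmatrix}1&j&b_j\\1&k&b_k\\1&l&b_l\end{vmatrix}
(k-j)(l-j)(l-k)\,s^{j+k+l-3}>0.
$$

Now $u''=6x\alpha_s+4x^3\alpha_{ss}$, and the same formula holds for $v$ and $\beta$. Hence $\alpha_sv''-\beta_su''>0$. Since $\varphi=2x^3\alpha_s$, Step 1 follows.

Call $x>0$ *bad* if $\varphi'(x)=0$ and $\varphi(x)<0$. By Step 1, it suffices to show that there are no bad points.

*Step 2: at a bad point, $\varphi''<0$.*

Since $xv=V-\omega$ and $V'=-2uV$, we have

$$x^2v'=V(P-1-2U),\qquad x^3v''=2V(1+2U+2U^2-x^2u'-P).$$

At a bad point $x^2u'<U$, and $v''<0$ by Step 1. Therefore

$$P>1+U+2U^2.$$

On the other hand, $UP=\sum_k kc_kx^{2k}\ge P-1$, so $P(1-U)\le1$. If $U\le\frac12$, these inequalities would give

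$$1>(1+U+2U^2)(1-U)=1+U^2(1-2U)\ge1.$$

Thus $U>\frac12$. It follows that $P>1+2U$, and hence $v'>0$. Also $2v+xv'=v+V'<0$. All three terms on the right of (7) are now negative, so $\varphi''=xu'''<0$.

*Step 3.* Suppose $x_0$ is bad. By Step 2 it is a strict local maximum of $\varphi$, and $\varphi(x_0)<0=\varphi(0)$. So $\varphi$ attains a negative minimum over $[0,x_0]$ at an interior point. That point is bad and has $\varphi''\ge0$, contradicting Step 2. ∎

### Conclusion

Fix $x>0$ and apply Lemma 1 to $f(\nu)=R''(\nu,x)$. Lemma 2 excludes the point $a_0$. Therefore

$$\int_0^au''(\omega,x)\,d\omega<0\qquad\text{for all }a,x>0. \tag{8}$$

Dividing by $a$ and letting $a\to0$ gives $u''(0,x)\le0$ for all $x>0$. Equality is impossible: it would force $u'''=0$, whereas (7) with $v\equiv0$ gives $u'''<0$.

So $\Psi''<0$ for every uniform law on $[-a,a]$, including $a=0$. Averaging over $a$, which is justified by (5), gives $\Psi''<0$ for every symmetric unimodal law.

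We have $\Psi(0)=0$, $\Psi'>0$, $\Psi\le1$, and

$$\Psi'(0)=\frac12\int\frac{\mu(d\omega)}{1+\omega^2}=\frac1{K_c}.$$

Thus $\Psi(x)/x$ decreases strictly and continuously from $1/K_c$ to $0$. Nonuniform stationary states correspond to $\Psi(x)/x=1/K$ with $r=\Psi(x)$, so the assertions about them follow.

A nonuniform wave of speed $\Omega$ has, after a rotation, the profile $q_{x,\omega-\Omega}$ with $x>0$. Self-consistency requires $\int v(\Omega-\omega,x)\,\mu(d\omega)=0$. For $\Omega>0$ and the uniform law on $[-a,a]$, this integral is

$$\frac1{2a}\int_{|\Omega-a|}^{\Omega+a}v(y,x)\,dy<0,$$

and for $a=0$ it is $v(\Omega,x)<0$. It is therefore negative for every mixture. The case $\Omega<0$ is symmetric. ∎

## 4. The response to a time-dependent field

Fix $T>0$ and a continuous field $h:[0,T]\to\mathbb C$ with $|h|\le K$. Write $\|\cdot\|$ for the norm of $L^2(0,T)$. When $h=Kr$, the Fourier coefficients of a solution of (1) satisfy

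$$\dot z_n=-n(\nu+Dn)z_n+\frac n2(hz_{n-1}-\bar hz_{n+1}),\qquad z_0=1, \tag{9}$$

with $\nu=-i\omega$.

For complex $\nu$ with $\operatorname{Re}\nu\ge-D$, define a *reference solution*, with $z_n(0)=0$ for $n\ge1$, as follows.

- If $D>0$, fix $m\ge3$ and solve (9) for $1\le n\le m$, with $z_{m+1}=0$.
- If $D=0$, follow Ott and Antonsen [OA] and take $z_n=z^n$, where
$$\dot z=-\nu z+\tfrac12(h-\bar hz^2),\qquad z(0)=0. \tag{10}$$
Here $|z|<1$ on $[0,T]$, because $\frac d{dt}|z|^2\le K(1-|z|^2)$.

In both cases put

$$W(\nu)=\int_0^T\bar hz_1\,dt,\qquad\gamma(y)=\operatorname{Re}W(-D-iy).$$

**Lemma 3.** *We have $\gamma\ge0$, and for $\sigma>0$,*

$$\operatorname{Re}W(\sigma-D-i\omega)=(p_\sigma*\gamma)(\omega). \tag{11}$$

*Moreover, with constants $c,C>0$ depending only on $K$ and $D$,*

$$
\int_{\mathbb R}\gamma\le\frac\pi2\|h\|^2,\qquad
\int_{\mathbb R}\frac{\gamma(y)}{1+y^2}\,dy\le\frac\pi2\|h\|^2-c\int_0^T|h|^4dt+C. \tag{12}
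$$

For $D=0$, the first inequality is a form of the nonlinear Plancherel identity [TT]. The energy in the proof is the one used by Dietert [Di], evaluated here at complex frequencies.

*Proof.* Let $E=\sum_{n\ge1}|z_n|^2/n$ and $\sigma=\operatorname{Re}\nu+D\ge0$. The field terms in (9) telescope, leaving

$$\dot E=-2\sum_{n\ge1}\big(\sigma+D(n-1)\big)|z_n|^2+\operatorname{Re}(\bar hz_1). \tag{13}$$

Integrating gives

$$\operatorname{Re}W\ge2\sigma\sum_{n\ge1}\|z_n\|^2\ge0. \tag{14}$$

Also $\dot E\le K\sqrt E$, so $W$ is bounded on the closed half-plane. It is continuous there and holomorphic inside. The Poisson formula now gives (11).

Take $\nu=\sigma-D$ real. Expanding the square below and using (14), we get

$$
\frac12\|h\|^2-\frac1\pi\int\frac{\sigma^2\gamma(y)}{\sigma^2+y^2}\,dy
=\frac12\|h\|^2-\sigma\operatorname{Re}W
\ge\frac12\|h-2\sigma z_1\|^2+2\sigma^2\sum_{n\ge2}\|z_n\|^2. \tag{15}
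$$

Letting $\sigma\to\infty$ proves the first inequality in (12).

For the second, take $\sigma=1$. Put $\xi=h-2z_1$ and $\Delta=|\xi|+|z_2|+|z_3|$. By (13), $\dot E\le-2E+K\sqrt E$, so $E\le K^2/4$. Thus $z_1$ and $\Delta$ are bounded in terms of $K$. Equation (9) gives

$$\dot z_1=\tfrac12(\xi-\bar hz_2),\qquad\dot z_2=2z_1^2+\xi z_1-2(1+D)z_2-\bar hz_3.$$

Consequently

$$\frac d{dt}\operatorname{Re}(z_2\bar z_1^2)\ge2|z_1|^4-C|z_1|^2\Delta-C\Delta^2\ge|z_1|^4-C'\Delta^2.$$

Since $|h|^4\le C(|z_1|^4+\Delta^2)$, integration gives $\int_0^T|h|^4\le C(1+\|\Delta\|^2)$. The right side of (15) is at least $\|\Delta\|^2/6$, which finishes the proof. ∎

Without noise, a single oscillator with any initial phase can be compared with the reference solution.

**Lemma 4.** *Let $D=0$ and $\dot\theta=\omega+\operatorname{Im}(he^{-i\theta})$. For every $\varepsilon>0$,*

$$\int_0^T\operatorname{Re}(\bar he^{i\theta})\,dt\le(p_\varepsilon*\gamma)(\omega)+\varepsilon T+\log4 .$$

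*Proof.* The function $\zeta=e^{i\theta}$ solves $\dot\zeta=i\omega\zeta+\frac12(h-\bar h\zeta^2)$. Let $z$ solve (10) with $\nu=\varepsilon-i\omega$. Then

$$
\frac d{dt}\log|\zeta-z|=\varepsilon\operatorname{Re}\frac z{\zeta-z}-\frac12\operatorname{Re}\big(\bar h(\zeta+z)\big),
\qquad
\frac d{dt}\log(1-|z|^2)=\frac{2\varepsilon|z|^2}{1-|z|^2}-\operatorname{Re}(\bar hz).
$$

Put $\Lambda=2\log\big((1-|z|^2)/|\zeta-z|\big)$. Since $|\zeta-z|\ge1-|z|$,

$$
\operatorname{Re}\big(\bar h(\zeta-z)\big)
=\dot\Lambda+2\varepsilon\Big(\operatorname{Re}\frac z{\zeta-z}-\frac{2|z|^2}{1-|z|^2}\Big)
\le\dot\Lambda+\frac{2\varepsilon|z|}{1+|z|}\le\dot\Lambda+\varepsilon.
$$

Finally, $\Lambda(0)=0$ and $\Lambda\le2\log(1+|z|)\le\log4$. Integrate and use (11). ∎

## 5. Proof of Theorem B

We first check the claims made about (3). For the uniform law on $[-a,a]$ and $D>0$,

$$g_D'(y)=\frac{p_D(y+a)-p_D(y-a)}{2a}<0\quad(y>0),\qquad g_D''(0)=\frac{p_D'(a)}a<0.$$

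The same signs hold for $a=0$, and hence for mixtures. So $g_D$ is symmetric unimodal with a nondegenerate maximum, and any such function satisfies (3).

Now take $h=Kr$. Lemma 3 gives

$$\int g_D\gamma\le\frac{K^2}{K_*}\|r\|^2. \tag{16}$$

If (3) holds, then $g_D\le\|g_D\|_\infty\big(1-\delta+\delta/(1+y^2)\big)$. Lemma 3 then gives the stronger bound

$$\int g_D\gamma\le\frac{K^2}{K_*}\|r\|^2-c\int_0^T|r|^4dt+C. \tag{17}$$

The constants are independent of $T$ and $m$.

By (9), $|r(t)-r(s)|\le\int\min\{2,(|\omega|+D+K)|t-s|\}\,\mu(d\omega)$. So $r$ is uniformly continuous, and it tends to zero if it lies in $L^2$ or $L^4$.

### The case $D=0$

Average Lemma 4 over the initial law and let $\varepsilon\to0$. This gives

$$K\|r\|^2\le\int g\gamma+\log4.$$

If $K<K_*$, then (16) gives assertion 3. If $K=K_*$, then (17) gives $r\in L^4(0,\infty)$. In both cases $r\to0$.

For assertion 2, fix $\theta_0$. Let $\zeta(t,\nu)$ solve the differential equation in (10) with $\zeta(0)=e^{i\theta_0}$. It is holomorphic in $\nu$, bounded by $1$ for $\operatorname{Re}\nu\ge0$, and satisfies

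$$\tfrac d{dt}|\zeta|^2\le-2\operatorname{Re}\nu\,|\zeta|^2+|h|.$$

Hence $\zeta(t,\nu)\to0$ whenever $\operatorname{Re}\nu>0$. By the Poisson formula, for each $n\ge1$,

$$\int\phi(\omega)\,\zeta(t,-i\omega)^n\,d\omega\to0$$

whenever $\phi$ is a translate of some $p_\sigma$. These functions span a dense subspace of $L^1$, so the limit holds for all $\phi\in L^1$.

Take $\phi$ to be the initial density at $\theta_0$ times a bounded test function of $\omega$, and integrate over $\theta_0$. Dominated convergence proves weak convergence to incoherence.

### The case $D>0$

In the coordinate $\theta-\omega t$, the drift and all its $\theta$-derivatives are bounded by $K$. By standard parabolic smoothing, for $t\ge1$ every $C^k$ norm of $q_t(\cdot|\omega)$ is bounded uniformly in $t$, $\omega$ and the initial data.

Let $f_n=\int e^{in\theta}q_t(d\theta|\omega)$, and put $E_\omega=\sum_{n\ge1}|f_n|^2/n$ and $\mathcal E=\int E_\omega\,d\mu$. As in (13),

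$$\dot E_\omega\le-2DE_\omega+K|r|,\qquad\dot{\mathcal E}\le-2D\mathcal E+K|r|^2. \tag{18}$$

Start the reference solution, with $\nu=-i\omega$, at a time $s\ge1$, and work on $[s,s+T]$. Put $d_n=f_n-z_n$ and $G=\sum_{n=1}^m|d_n|^2/n$. Since $d_0=0$ and $|f_{m+1}|\le1$,

$$\dot G=-2D\sum_{n=1}^mn|d_n|^2-\operatorname{Re}(\bar hf_{m+1}\bar d_m)\le-DG+\frac{K^2}{4Dm}.$$

Thus $|d_1(t)|\le e^{-D(t-s)/2}E_\omega(s)^{1/2}+K/(2D\sqrt m)$. Since $K|r|^2=\int\operatorname{Re}(\bar hf_1)\,d\mu$, formula (11) gives

$$K\|r\|^2\le\int g_D\gamma+K\mathcal E(s)^{1/2}\min\Big\{\frac{\|r\|}{\sqrt D},\frac2D\Big\}+\frac{K^2T}{2D\sqrt m}.$$

Insert (16) or (17), let $m\to\infty$, and then let $T\to\infty$. If $K=K_*$, we obtain $r\in L^4$. If $K<K_*$, we obtain

$$\int_s^\infty|r|^2dt\le\frac{\mathcal E(s)}{D(1-K/K_*)^2}.$$

In both cases $r\to0$. Then (18) gives $\sup_\omega E_\omega\to0$, and interpolation with the $C^k$ bounds gives uniform convergence.

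When $K<K_*$, the last estimate and (18) also give

$$\mathcal E(t)+2D\int_s^t\mathcal E\le C_1\mathcal E(s)\qquad(t\ge s\ge1).$$

Hence $(t-s)\mathcal E(t)\le C_1\int_s^t\mathcal E\le C_1^2\mathcal E(s)/(2D)$. So $\mathcal E$ at least halves over every time interval of length $C_1^2/D$, and it decays exponentially. Since $|r|^2\le\mathcal E$, the preceding convergence is exponential. ∎

## 6. Proof of Theorem C

We apply Lemma 4 with a different $\varepsilon$ for each oscillator. Larger values are needed only where the frequencies cluster.

**Lemma 5.** *Let $\omega_1,\dots,\omega_N$ be independent with density $g\le M$, and let $M'>M$. There are functions $\varepsilon_j>0$ of the sample such that*

$$\sup_y\frac1N\sum_jp_{\varepsilon_j}(y-\omega_j)\le M',\qquad\mathbb E\sum_j\varepsilon_j\le C(M,M').$$

*Proof.* Choose $\eta$, the reciprocal of a positive integer, with $(1+\eta)(1+2\eta)M\le M'$. Let $L$ be a large multiple of $1/\eta$, depending only on $\eta$.

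The *cells of level $k\ge0$* are the intervals $[n\ell_k,(n+1)\ell_k)$, $n\in\mathbb Z$, where $\ell_k=4^kL/(NM)$. Give them capacities $\kappa_0=(1+\eta)L$ and $\kappa_k=\eta L2^k$ for $k\ge1$.

Successively for $k=0,1,\dots$, each cell of level $k$ accepts as many of its not yet accepted sample points as its capacity allows, in order of index. Every point is eventually accepted. A point accepted at level $k$ receives $\varepsilon_j=\ell_k/\eta$.

*The supremum.* The kernel $p_\varepsilon$ has integral $1$ and total variation $2/(\pi\varepsilon)$. For $\varepsilon=\ell_k/\eta$, summing over the cells $I$ of level $k$ gives

$$\sum_I\sup_{\omega\in I}p_\varepsilon(y-\omega)\le\frac1{\ell_k}+\frac2{\pi\varepsilon}\le\frac{1+\eta}{\ell_k}.$$

The supremum in the lemma is therefore at most

$$(1+\eta)\sum_{k\ge0}\frac{\kappa_k}{N\ell_k}=(1+\eta)(1+2\eta)M\le M'.$$

*The expectation.* For a cell $I$ of level $k$, let $Z_I$ be the number of its points still unaccepted after level $k$. Put $\lambda=\log(1+\eta)$ and $a_I=\mathbb Ee^{\lambda Z_I}-1$. We use the inequality

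$$e^{\lambda(S-\kappa)_+}-1\le e^{-\lambda\kappa}(e^{\lambda S}-1)\qquad(S,\kappa\ge0).$$

At level $0$, the number of points in $I$ is binomial with mean $b_I\le L$. For $L$ large,

$$a_I\le e^{-\lambda\kappa_0}(e^{\eta b_I}-1)\le\frac{b_I}L\,e^{-L[(1+\eta)\log(1+\eta)-\eta]}\le\frac{b_I}{4L}\le\frac14.$$

At level $k\ge1$ we have $Z_I=(\sum_JZ_J-\kappa_k)_+$, where $J$ runs over the four subcells of $I$. The $Z_J$ are nondecreasing functions of disjoint sets of multinomial counts. Multinomial counts are negatively associated [JP], so $\mathbb E\prod_Je^{\lambda Z_J}\le\prod_J\mathbb Ee^{\lambda Z_J}$. Assuming inductively that $a_J\le\frac14$, we get, for $L$ large,

$$a_I\le e^{-\lambda\kappa_k}\Big(\prod_J(1+a_J)-1\Big)\le2e^{-\lambda\kappa_k}\sum_Ja_J\le\frac18\sum_Ja_J.$$

This closes the induction. It also shows that the sum of $a_I$ over level $k$ is at most $8^{-k}N/(4L)$.

Since $\mathbb EZ_I\le a_I/\lambda$, the expected number of points accepted at level $k$ is $O(8^{-k}N)$. Each receives $\varepsilon_j=O(4^k/N)$. Summing over $k$ proves the lemma. ∎

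**Upper bound.** Choose $M'>\|g\|_\infty$ with $\rho=\pi KM'/2<1$. Apply Lemma 4 to oscillator $j$, with $h=Kr_N$ and $\varepsilon=\varepsilon_j$, and average over $j$. By (12),

$$
K\|r_N\|^2\le M'\int\gamma+\frac TN\sum_j\varepsilon_j+\log4
\le\rho K\|r_N\|^2+\frac TN\sum_j\varepsilon_j+\log4.
$$

This is the claimed bound, with $X_N=\sum_j\varepsilon_j/(K(1-\rho))$.

**Lower bound.** The vector field (2) has divergence $K(1-N|r_N|^2)$. The Jacobian of its time-$n$ flow is therefore

$$J_n=\exp\Big(K\int_0^n(1-N|r_N|^2)\,dt\Big).$$

The flow is a diffeomorphism of $\mathbb T^N$, so $J_n$ has mean $1$ under the uniform measure. By Markov's inequality and the Borel–Cantelli lemma, almost every initial condition satisfies $J_n\le n^2$ for all large $n$. Taking logarithms and dividing by $n$ gives the lower bound. ∎

## 7. Proof of Theorem D

**Lemma 6.** *Let $D=0$ and $h\in C^1$, and define $x>0$ by $x^2=\|h\|^2/T$. For every symmetric unimodal density $\phi$,*

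$$\frac1T\int\phi\gamma\le\int\phi(\omega)\sqrt{(x^2-\omega^2)_+}\,d\omega.$$

*Proof.* We need two properties of $W$.

*Behaviour at infinity.* In Duhamel's formula for (10), integrate the term linear in $h$ by parts and use $|z|^2\le|z|$. Gronwall's inequality gives $\sup_t|z|=O(1/|\nu|)$ on $\operatorname{Re}\nu\ge0$. Multiplying (10) by $\bar h$ and integrating by parts then gives

$$W(\nu)=\frac{Tx^2}{2\nu}+O(|\nu|^{-2}).$$

*The function $\Theta(\omega)=\omega T+\operatorname{Im}W(i\omega)$ is strictly increasing.* This is the usual monotonicity of the phase for a Dirac system. To verify it, let

$$\dot Y=\frac12\begin{pmatrix}\nu&\bar h\\h&-\nu\end{pmatrix}Y,\qquad Y(0)=\mathrm{Id},$$

and let $(A,B)$ be the first column of $Y$. Then $z=B/A$ and $A(T)^2=e^{\nu T+W(\nu)}$.

For imaginary $\nu$, the second column is $(\bar B,\bar A)$, and $|A|^2-|B|^2=1$. Hence $Y^{-1}=JY^*J$ with $J=\operatorname{diag}(1,-1)$. Variation of constants gives $\partial_\nu Y(T)=\frac12Y(T)J\int_0^TY^*Y\,dt$. Therefore

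$$
\Theta'=2\operatorname{Re}\frac{\partial_\nu A(T)}{A(T)}
=\int_0^T(|A|^2+|B|^2)\,dt-2\operatorname{Re}\Big(\frac{\bar B(T)}{A(T)}\int_0^TAB\,dt\Big)>0.
$$

Now apply Lemma 1 to

$$f(\nu)=\frac{W(\nu)+\overline{W(\bar\nu)}}{2T}-\big(\sqrt{\nu^2+x^2}-\nu\big),$$

which is $O(|\nu|^{-2})$. Here

$$2H(a)=\int_{-a}^a\Big(\frac{\gamma(\omega)}T-\sqrt{(x^2-\omega^2)_+}\Big)d\omega.$$

On $[x,\infty)$, the function $H$ is nondecreasing and tends to zero, so it is nonpositive there. A positive maximum would thus occur at some $a_0<x$. But at such a point

$$\operatorname{Im}f(ia_0)=\frac{\Theta(a_0)-\Theta(-a_0)}{2T}>0,$$

contradicting Lemma 1. So $H\le0$. This proves the lemma for uniform densities, and hence for their mixtures. ∎

To prove Theorem D, choose any initial phases for each $N$. Put $h=Kr_N$, $T=T_N$ and $x_N^2=\|h\|^2/T_N$. Let $x>0$ be a limit point of the bounded sequence $x_N$.

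Fix $\varepsilon>0$ and average Lemma 4 over the oscillators. The density $p_\varepsilon*g$ is symmetric unimodal, as shown in §5. Lemma 6 and (12) give

$$
\frac{x_N^2}K\le\int(p_\varepsilon*g)(\omega)\sqrt{(x_N^2-\omega^2)_+}\,d\omega
+\frac{\pi K^2}2\|p_\varepsilon*(\mu_N-g)\|_\infty+\varepsilon+\frac{\log4}{T_N}.
$$

The translates of $p_\varepsilon$ are uniformly bounded and Lipschitz, so the sup norm tends to zero by weak convergence. Letting $N\to\infty$ and then $\varepsilon\to0$, we obtain

$$\frac1K\le Q(x):=\frac1{x^2}\int g(\omega)\sqrt{(x^2-\omega^2)_+}\,d\omega=\int_{-1}^1\sqrt{1-s^2}\,g(xs)\,ds.$$

The function $Q$ is continuous on $(0,\infty)$ and tends to zero at infinity. So $KQ(x')=1$ for some $x'\ge x$. By the definition of $r_\infty$, this gives $x\le Kr_\infty(K)$. ∎
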